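\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\VB}{VB}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\def\sHom{\mathop{\mathcal H\mathit{om}}\nolimits}
\def\fK{\mathbf k} \def\ZZ{\mathbb Z} \def\RR{\mathbb R}
\def\bA{\mathbb A} \def\tA{\tilde A} \def\ga{\mathfrak a}
\def\kH{\mathcal H} \def\kK{\mathcal K} \def\kI{\mathcal I}
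\def\kO{\mathcal O} \def\kS{\mathcal S} \def\kT{\mathcal T}
\def\kF{\mathcal F} \def\kE{\mathcal E} \def\rH{\mathrm H}
\def\al{\alpha} \def\be{\beta} \def\de{\delta} \def\eps{\varepsilon}
\def\La{\Lambda} \def\ka{\kappa} \def\vi{\varphi}
\def\cm{Cohen--Macaulay}

\title[Optimal Kahn reduction]{The optimal Kahn reduction for non-commutative surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a form of Kahn's correspondence for non-commutative surface singularities in which \cm\ modules correspond to semistable vector bundles on an exceptional cycle. We find all cycles for which it is one-to-one, and show that for a canonical cycle the reduction functor is full. This determines the \cm\ type of every normal non-commutative surface singularity. There is no restriction on the characteristic or on the ramification.
\end{abstract}

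\maketitle
\tableofcontents

\section*{Introduction}

Kahn \cite{kahn} described \cm\ modules over a normal surface singularity by vector bundles on a sufficiently thick exceptional cycle. In characteristic $0$ his method shows that log canonical singularities are \cm\ finite or tame \cite{kahn,dgk}. Drozd, Greuel and Kashuba expected all the others to be wild. For complex Gorenstein singularities this was proved in \cite{fr}, in the sense that there are families of unbounded dimension; a result of Drozd and Greuel on rational singularities is reported in \cite{bd}. A normal order in characteristic $0$ is \cm\ finite exactly when it is log terminal \cite{art,chi}. Drozd and Gavran \cite[Theorem 2.13]{dg} carried Kahn's correspondence over to maximal orders, using the resolutions of \cite{ci}, and deduced a tameness criterion in the ``good elliptic'' case. In their theorem, as in Kahn's, the conditions on the cycle are only sufficient, the image is described through an extension of the bundle to the doubled cycle, and an indecomposable module can have a decomposable reduction.

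Here we remove these three defects. We replace the reflexive pull-back of a module by its \emph{semistable model} (Section 3). The main result is Theorem~\ref{main}. For every effective cycle $Z=\sum z_vE_v$ the image of the resulting reduction consists of the semistable bundles. The reduction is one-to-one on isomorphism classes \emph{if and only if} $z_v+a_v\ge0$ for all $v$, where $a_v$ are the log discrepancies of the order. For a canonical cycle, which is $0$ in the log canonical case, the functor is full and preserves indecomposability. The price is that the order on the resolution is not maximal along the exceptional curve and depends on a bound for the rank. The resolutions we need are constructed in Section 2, also when the characteristic divides the index. In Section 5 we deduce that the singularity is \cm\ finite if it is log terminal, tame if it is log canonical but not log terminal, and wild otherwise. Discrepancies must be computed from the different: Example~\ref{ex2} shows that the ramification curves and their indices do not determine the type.

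Several ideas are borrowed. The norms of Section 1 are those of \cite{gi}, and split norms are gauges in the sense of \cite{tw}. Section 2 is modelled on Kato's cleaning of ramification \cite{kato} and on the different function of \cite{ctt}. The modifications in Section 3 are an infinitesimal form of Langton's \cite{lan}, which Chen and Sun \cite{cs} applied to an irreducible exceptional divisor. Bundles are lifted from a cycle as in \cite{kahn,dg}.

\section{Preliminaries}

Let $\fK$ be an algebraically closed field of any characteristic. Let $(R,\mathfrak m)$ be a complete normal noetherian local $\fK$-algebra of dimension $2$ with residue field $\fK$ and field of fractions $K$, and let $X=\Spec R$. Let $A$ be a reflexive $R$-order in a central simple $K$-algebra $D$ of dimension $n^2$, hereditary at all primes of height $1$. This includes the maximal orders, that is, the normal singularities of \cite{dg}. The category $\CM(A)$ consists of the finitely generated $A$-modules which are reflexive over $R$. Ranks are taken over $R$.

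\begin{defin}[Cf. {\cite[Section 4]{dgk}}]
A \emph{family} over a smooth affine curve $\Spec\Gamma$ is a finitely generated module over the $\mathfrak m$-adic completion $A\hat\otimes\Gamma$, flat over $\Gamma$, with \cm\ fibres. We call $A$ \emph{\cm\ finite} if $\CM(A)$ has finitely many indecomposables. We call it \emph{tame} if it is not finite and, in each rank, almost all indecomposables are fibres of finitely many families. We call it \emph{wild} if there is a finitely generated $A$-$\fK\langle x,y\rangle$-bimodule, flat over $\fK\langle x,y\rangle$, such that tensoring with it sends finite dimensional modules to $\CM(A)$, indecomposable ones to indecomposable ones, and non-isomorphic ones to non-isomorphic ones.
\end{defin}

Let $V$ be a finite dimensional space over a skew field with a discrete valuation $\ord$. A \emph{norm} on $V$ is a function $w:V\to\RR\cup\{\infty\}$ such that $w(\sum\lambda_if_i)=\min(\ord\lambda_i+w(f_i))$ for some basis with all $w(f_i)$ finite, called \emph{orthogonal}. Equivalently, the sets $V_\al=\{w\ge\al\}$ form a filtration by lattices compatible with $\ord$. Put $\gr V=\bigoplus V_\al/V_{>\al}$. Subspaces, quotients, exterior powers and spaces of linear maps inherit norms. Two norms have a common orthogonal basis, and norms on $V$ correspond to norms on its completion.

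Norms on algebras and on their modules are assumed to satisfy $w(1)=0$ and $w(df)\ge w(d)+w(f)$. We use the same terms over a graded skew field; then valuations and norms are defined on homogeneous elements only. A \emph{shift} adds a constant to the norm and, in the graded case, another constant to the degrees.

\begin{lemma}\label{split}
Let $\Delta$ be a (graded) skew field, finite over a complete discretely valued central (graded) subfield, and let $Q=\End_\Delta S$. Call a norm on $Q$ \emph{split} if it is the operator norm of a norm on $S$.
\begin{enumerate}
\item If $w$ is split, $\gr Q$ is graded simple. There is a primitive idempotent $e$ with $w(e)=0$ such that every normed $Q$-module is an orthogonal sum of shifts of $Qe$.
\item For every norm $w$ on the algebra $Q$ there is a split norm $w'\ge w$. If $\gr_wQ$ is graded simple, then $w=w'$.
\item Let $\tr$ be a non-zero (homogeneous) trace form on $\Delta$, of norm $s$, extended to $Q$ by the matrix trace. If $w$ is split, the dual norm $w^*(f)=\min_g(\ord\tr(fg)-w(g))$ equals $w+s$.
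\end{enumerate}
\end{lemma}
\begin{proof}
An orthogonal basis of $S$ gives matrix units with $w(e_{ij})=-w(e_{ji})$. They reduce (1) and (3) to the case $Q=\Delta$, which is clear. For (2), take any norm $w_0$ on $S$, and let $w'$ be the operator norm of $f\mapsto\min_d(w_0(df)-w(d))$. If $\gr_wQ$ is graded simple, the unital homomorphism $\gr_wQ\to\gr_{w'}Q$ is injective, which means that $w=w'$.
\end{proof}

Let $Y\to X$ be a projective resolution with reduced exceptional curve $E=\bigcup_{v\in I}E_v\ne\emptyset$. We index all prime divisors $E_v$ of $Y$ by their valuations, and write $\fK_v$ for their function fields. For $v\notin I$ let $A_v$ be the localization of $A$. For $v\in I$ choose a maximal $\kO_{Y,v}$-order $A_v\supset A$. Define $e_v$ by $(\rad A_v)^{e_v}=\mathfrak m_vA_v$, and a norm $w_v$ on $D$ by placing $(\rad A_v)^j$ in degree $j/e_v$.

The completion of $D$ at $v$ is a matrix algebra over a skew field $\Delta_v$ of some index $n_v\mid n$, and $w_v$ is split by the structure of hereditary orders \cite[\S39]{rei}. The residue algebra $\ell_v$ of $\Delta_v$ is commutative, because $\fK_v$ is a $C_1$-field. It is a simple extension of $\fK_v$, because $\fK_v$ has degree of imperfection at most $1$. So neither the residue degree nor the ramification index exceeds $n_v$. Their product is $n_v^2$, hence both equal $n_v$, and
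\[
 G_v:=\gr\Delta_v=\ell_v[\varpi^{\pm1};\sigma],\qquad \deg\varpi=1/n_v .
\]
In particular $n_v\mid e_v$, with equality if $A_v$ is maximal. By \cite[Proposition 1.7]{jw}, $\ell_v/\fK_v$ is normal and $\sigma$ generates its automorphism group. Let $C_v$ be the normalization of $E_v$ in $\ell_v$, and $g_v$ its genus if $v\in I$.

Let $\de_v$ be the norm of the reduced trace of $\Delta_v$. Then $0\le\de_v\in\frac1{n_v}\ZZ$, and $\de_v=0$ if $n_v\neq0$ in $\fK$. The different of $A_v$ has exponent $1-1/e_v+\de_v$.

\begin{defin}
The resolution is \emph{good} if $\Sigma=E\cup\bigcup_{e_v>1}E_v$ has simple normal crossings. A closed point of $Y$ is then either a \emph{node} of $\Sigma$ or a \emph{free point}. Put
\[
 L=K_Y+\sum_{v\in I}(1+\de_v)E_v+\sum_{v\notin I}(1-1/e_v+\de_v)E_v .
\]
The \emph{log discrepancies} are the coefficients of the rational cycle $\ga=\sum_{v\in I}a_vE_v$ such that $\ga\cdot E_v=L\cdot E_v$ for all $v\in I$. We call $A$ \emph{log terminal} (\emph{log canonical}) if all $a_v>0$ (all $a_v\ge0$) on all good resolutions.
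\end{defin}

By the projection formula, $a_v$ does not change under further blow-ups. If $n\ne0$ in $\fK$, these are the log discrepancies of the pair $(X,\sum(1-1/e_v)E_v)$ used in \cite{ci,chi}. From now on $Y$ is good.

\begin{defin}
A \emph{parabolic bundle} $F$ is a module $M\in\CM(A)$ together with a norm $w_v$ on the $D$-module $V=K\otimes_RM$ for each $v\in I$. We call it a \emph{model} of $M$. For $v\notin I$ we define $w_v$ by placing $(\rad A_v)^jM_v$ in degree $j/e_v$.

For an $\RR$-divisor $Z=\sum z_vE_v$, let $F_Z$ be the subsheaf of $V$ given by $w_v\ge z_v$ for all $v$. In $F_{>Z}$ the inequalities with $v\in I$ are strict. If $z_v\in\frac1{e_v}\ZZ$ for $v\notin I$, the \emph{twist} $F(Z)$ has the norms $w_v+z_v$. The space $\Hom_D(V,V')$ with the operator norms is denoted by $\sHom(F,F')$. Morphisms are the global sections of $\sHom(F,F')_0$. We write $\bA$ for the model of $A$ given by the norms chosen on $D$.
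\end{defin}

Let $y$ be a closed point of $E_v\subset\Sigma$. Let $E_u$ be the second branch of $\Sigma$ at $y$, or any transversal curve if $y$ is free, and let $t_v,t_u$ be local equations. Extend $\ord_y$ to $\gr_vK=\fK_v[t_v^{\pm1}]$ by $\ord_yt_v=0$. Write $F_{\al,\be}$ for the stalk of $F_{\al E_v+\be E_u}$ at $y$. The images of the $F_{\al,\be}$ in $\gr_v^\al V$ define a norm $\nu_y$. We denote by $\gr_vF$ the module $\gr_vV$ over $\bar D_v=\gr_vD$, equipped with all the norms $\nu_y$.

\begin{lemma}\label{basis}
There are a basis $f_i$ of $V$ and real numbers $\al_i,\be_i$ such that
\[
 F_{\al,\be}=\bigoplus\nolimits_i t_v^{\lceil\al-\al_i\rceil}t_u^{\lceil\be-\be_i\rceil}\kO_{Y,y}f_i .
\]
Hence at a node the \emph{fibre} $F|_y=\bigoplus F_{\al,\be}/(F_{>\al,\be}+F_{\al,>\be})$ is the associated graded module of both $\gr_vF$ and $\gr_uF$. The same holds for $\sHom(F,F')$.
\end{lemma}
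\begin{proof}
Choose $\nu_y$-orthogonal bases of $\gr_v^\al V$ for $0\le\al<1$, and lift them to $f_i\in F_{\al_i,\be_i}$. The right-hand side maps onto $F_{\al,\be}/F_{>\al,\be}$ for every $\al$. So it maps onto $F_{\al,\be}/t_vF_{\al,\be}$, and Nakayama's lemma applies.
\end{proof}

\section{Log resolutions}

Keep the notation of Lemma~\ref{basis}; note that $\de_u=0$ if $y$ is free. The points $x\in C_v$ over $y$ are permuted transitively by $\sigma$. Write their ramification index as $1/\rho$, where $\rho=\rho(v,y)$. There are $\rho n_v$ of them, so $\rho\ge1/n_v$.

The completion of $\bar D_v$ at $y$ is a graded matrix algebra over the graded skew field $G_x=\ell_x[g^{\pm1}]$. Here $\ell_x$ is the completion of $\ell_v$ at $x$, its value group is $\rho\ZZ$, and $g=\varpi^{\rho n_v}$ has degree $\rho$. The reduced trace induces a trace form $\tr:\bar D_v\to\gr_vK$ of degree $\de_v$. Let $s(v,y)$ be its norm on $G_x$, and put
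\[
 \zeta(v,y)=\de_u-s(v,y).
\]
This number does not depend on the maximal orders chosen.

\begin{lemma}\label{zeta}
\begin{enumerate}
\item At a node, $\zeta(v,y)\ge0$. Equality holds if and only if the norm $\nu_y$ on $\bar D_v$ is split, and if and only if $\zeta(u,y)=0$. In this case $\rho(v,y)=\rho(u,y)=:\rho_y$, and the shifts which preserve a simple graded $\bA|_y$-module form the lattice $\rho_y\ZZ^2$.
\item At a free point, $\zeta(v,y)\ge1-\rho$. If equality holds, the completion of $\{\nu_y\ge0\}\subset\bar D_v$ is a graded matrix ring over $\hat\kO_{C_v,x}[g_1^{\pm1}]$ for some $g_1\in\ell_xg$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{split}(3), the norm dual to $w_v$ is $w_v+\de_v$, for every $v$. Comparing a basis from Lemma~\ref{basis} with its dual basis, we get $\nu_y^*=\nu_y+\de_u$. Choose a split norm $\nu'\ge\nu_y$. Then $\nu'+s(v,y)=\nu'^*\le\nu_y^*$, so
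\[
 \nu_y\le\nu'\le\nu_y+\zeta(v,y).
\]
(1) We see that $\zeta\ge0$, with equality exactly when $\nu_y$ is split. By Lemma~\ref{split} this means that $\bA|_y$ is graded simple, a condition symmetric in $u$ and $v$. The shifts in question are the bidegrees of $\gr G_x$. They form a lattice of covolume $\rho(v,y)^2$ containing $(0,\rho(v,y))$. By symmetry it has covolume $\rho(u,y)^2$ and contains $(\rho(u,y),0)$.

(2) Here $\nu_y$ is integer valued. If $\zeta<1$, the fractional parts of the values of $\nu'$ are at most $\zeta$. The set of these values is stable under adding $\rho\ZZ$. So $\zeta\ge1-\rho$, and in case of equality all values lie in $\rho\ZZ$. Then $\{\nu_y\ge0\}=\{\nu'\ge0\}$, and after rescaling by elements of $\ell_x$ the matrix units and $g$ have norm $0$.
\end{proof}

\begin{defin}
A closed point is \emph{regular} if equality holds for it in Lemma~\ref{zeta}. A good resolution is a \emph{log resolution} if all its closed points are regular.
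\end{defin}

Put $L^+=K_Y+\sum_{E_v\subset\Sigma}(1+\de_v)E_v$.

\begin{lemma}\label{adj}
For $v\in I$ we have
\[
 L^+\cdot E_v=\frac{2g_v-2}{n_v}+\sum_{y\text{ node}}(\zeta+\rho)(v,y)+\sum_{y\text{ free}}(\zeta+\rho-1)(v,y),
\]
where almost all terms are zero. In particular, almost all points are regular.
\end{lemma}
\begin{proof}
Take $0\ne c\in G_v$ of degree $-\de_v$, and put $\lambda(f)=\tr(fc)$ for $f\in\ell_v$. Then $\lambda\ne0$, and the trace identity shows that $c$ commutes with $\ell_v$. We regard $\lambda:\ell_v\to\fK_v$ as a rational section of the relative dualizing sheaf of $C_v\to E_v$. So $\sum_x\ord_x\lambda=2g_v-2-n_v(2g(E_v)-2)$. If $\nu_x$ is the valuation of $G_x$, then
\[
 s(v,y)+1-\rho=\rho\ord_x\lambda-\nu_x(c).
\]
Write $c^{n_v}=ft^{-n_v\de_v}$ with $f\in\ell_v$ and $t\in\gr_v^1K$. We have $\sum_x\ord_xf=0$ and $\sum_y\ord_yt=-E_v^2$. Divide the displayed equality by $\rho n_v$ and sum over all $x$:
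\[
 \sum\nolimits_y(s+1-\rho)(v,y)=\frac{2g_v-2}{n_v}-(2g(E_v)-2)-\de_vE_v^2 .
\]
It remains to use $L^+\cdot E_v=2g(E_v)-2+\de_vE_v^2+\sum_{y\text{ node}}(1+\de_u)$.
\end{proof}

\begin{theorem}\label{res}
Every good resolution becomes a log resolution after finitely many blow-ups of closed points. If $n\neq0$ in $\fK$, it is one already.
\end{theorem}
\begin{proof}
Blow up a point $y\in E_v$. Let $E_w$ be the new curve, $y'$ the new node on $E_v$, and $m=\de_v+\de_u-\de_w\in\frac1n\ZZ$. The new local equation of $E_v$ is $t_v/t_u$, so $\ord_{y'}=\ord_y+\deg$ on $\gr_vK$. Hence $s(v,y')=s(v,y)+\de_v$ and
\begin{equation}\label{blow}
 \zeta(v,y')=\zeta(v,y)-m .
\end{equation}
The new $L^+$ is the pull-back of the old one plus $-mE_w$ if $y$ is a node, and plus $(1-m)E_w$ if $y$ is free.

Let $y$ be a node, and $y',y''$ the two new nodes. Lemma~\ref{adj} gives
\[
 m=L^+\cdot E_w\ge\zeta(w,y')+\zeta(w,y'').
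\]
If $m=0$, then $y'$ is regular, and so is $y$ by \eqref{blow}. Thus $m\ge1/n$ for an irregular node, and blowing it up lowers the sum of $\zeta$ over all branches at all nodes by at least $m$. So finitely many such blow-ups make all nodes regular. We call this \emph{cleaning}.

Suppose that all nodes are regular, and let $y\in E_v$ be an irregular free point. Blow it up and clean. We get a chain $E_v,B_1,\dots,B_r$. After the first blow-up, $\zeta(v,E_v\cap B_1)+\sum L^+\cdot B_i$ equals $\zeta(v,y)-1$. Each blow-up of a node lowers this quantity by the corresponding $m$. If $m'$ is the sum of these numbers, we end with
\[
 \sum\nolimits_iL^+\cdot B_i=\zeta(v,y)-1-m'.
\]
Let $\rho_i$ be the value of $\rho$ at the node preceding $B_i$, and put $\rho_{r+1}=0$. Let $y_1$ be a free point of $B_j$. By Lemmas~\ref{zeta} and~\ref{adj} and the bound $\rho(w,\cdot)\ge1/n_w$,
\[
 L^+\cdot B_i\ge
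 \begin{cases}0,&i<j,\\ \zeta(B_j,y_1)-1+\rho_{j+1},&i=j,\\ \rho_{i+1}-\rho_i,&i>j.\end{cases}
\]
Summing, we get $\zeta(B_j,y_1)\le\zeta(v,y)-m'$.

Repeat this at all irregular free points. If the process does not stop, K\"onig's lemma gives an infinite sequence $y,y_1,y_2,\dots$ of such points, each lying on the chain produced by the previous one. As $\zeta\ge0$, from some step on no cleaning is needed. Then \eqref{blow} gives $m=\zeta>0$ at every step. So the numbers $\de$ of the successive curves strictly decrease in $\frac1n\ZZ_{\ge0}$, which is impossible.

If $n\ne0$ in $\fK$, then always $m=0$. So all nodes are regular, and \eqref{blow} gives $\zeta=0\le1-\rho$ at free points.
\end{proof}

\section{Semistable models}

For $v\in I$ let $\kT_v$ be the category of finitely generated graded $\bar D_v$-modules $W$ with a norm $\nu_y$ at every closed point $y\in E_v$. We require that $\nu_y$ takes values in $\ZZ$ at free points and in $\frac1{e_u}\ZZ$ on curves $E_u$ with $u\notin I$, and that $W$ has a homogeneous basis which is orthogonal of norm $0$ at almost all $y$. Morphisms have degree $0$ and do not decrease norms. If $f_1,\dots,f_r$ is a homogeneous basis over $\gr_vK$, put
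\[
 \deg W=\sum\nolimits_y\nu_y(f_1\wedge\dots\wedge f_r)+E_v^2\sum\nolimits_i\deg f_i,\qquad\mu(W)=\deg W/r .
\]
This does not depend on the basis and is additive for submodules and quotients. The degrees of graded submodules form a discrete set bounded above. So semistability and the extreme Harder--Narasimhan slopes $\mu_{\min},\mu_{\max}$ are defined as usual.

Suppose that $\vi:W\to W'$ is a non-zero homomorphism of degree $\al$ with $\nu_y(\vi)\ge\be_y$, where almost all $\be_y=0$. Regarding its image as a quotient and as a submodule, we get
\begin{equation}\label{slope}
 \mu_{\min}(W)+\al E_v^2+\sum\nolimits_y\be_y\le\mu_{\max}(W').
\end{equation}

A parabolic bundle $F$ is called \emph{semistable} if every $\gr_vF$, $v\in I$, is semistable of slope $0$. Twisting by $Z$ adds $Z\cdot E_v$ to all slopes on $E_v$. We shall use that the intersection matrix of $E$ is negative definite and that its inverse has non-positive entries.

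\begin{theorem}[Cf. {\cite[Theorem 2.1]{dg}}]\label{model}
The forgetful functor is an equivalence from the category of semistable parabolic bundles to $\CM(A)$. There is a cycle $Z_1$ such that it is given by $F\mapsto\rH^0(Y,F_{-Z_1})$.
\end{theorem}
\begin{proof}
Let $F,F'$ be semistable models of $M,M'$, let $0\ne\vi\in\Hom_A(M,M')$, and put $Z=\sum_{v\in I}w_v(\vi)E_v$. By \eqref{slope}, applied to $\gr_v\vi$, we have $Z\cdot E_v\le0$ for all $v$. So $Z\ge0$, and the functor is fully faithful. The same argument for maps from $\bA$ gives $Z\cdot E_v\le-\mu_{\min}(\gr_v\bA)$. So $Z\ge-Z_1$ for a fixed $Z_1$, which is the second claim.

To construct models we make two remarks. First, if $w_u$ is increased, the norms $\nu_y$ on $\gr_vF$ for $v\ne u$ do not decrease. Hence neither does $\mu_{\min}(\gr_vF)$.

Second, let $\eps>0$ be less than the distance between any two distinct values of $w_v$. Then the norms $w'$ with $w_v\le w'\le w_v+\eps$ correspond to the decreasing filtrations $(W_\eta)_{0\le\eta\le\eps}$ of $\gr_vF$ by graded submodules; namely, $W_\eta^\al$ is the image of $\{w'\ge\al+\eta\}$. The object of $\kT_v$ defined by $w'$ is the direct sum of the $W_\eta/W_{>\eta}$, with the subquotient norms and with degrees raised by $\eta$. Raising the degrees adds $\eta E_v^2$ to the slopes.

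Now fix $M\ne0$. Twisting any model by an ample cycle, we get a model $F^0$ with $\mu_{\min}(\gr_vF^0)\ge0$ for all $v$. Consider all models $F$ with this property whose norms satisfy $w_v\ge w^0_v$. Let $z_v$ be the difference of the two norms on $\det V$. By Lemma~\ref{basis},
\[
 \Big(\sum z_uE_u\Big)\cdot E_v=\deg\gr_vF-\deg\gr_vF^0\ge-\deg\gr_vF^0 .
\]
So the $z_v$ are bounded above. The difference of two comparable norms is at most their difference on $\det V$. Hence an increasing chain of such models converges uniformly to a model $F$. For small $\eps$ the chain has a member with $w'_v\ge w_v-\eps$, and the two remarks give $\mu_{\min}(\gr_vF)\ge\eps E_v^2$. So $F$ is again in our set.

By Zorn's lemma the set has a maximal element $F$. Suppose that $\mu_{\max}(\gr_vF)>0$, and let $W$ be the first term of the Harder--Narasimhan filtration. Increase $w_v$ using the filtration with $W_\eta=W$ for $0<\eta\le\eps$. For small $\eps$ the two remarks show that we stay in the set, a contradiction. So $\mu_{\max}\le0\le\mu_{\min}$ on every $E_v$, and $F$ is semistable.
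\end{proof}

Let $\kT$ be the category of collections $W=(W_v)_{v\in I}$, $W_v\in\kT_v$, together with isomorphisms of graded $\bA|_y$-modules $W_u|_y\simeq W_v|_y$ at the nodes of $E$. Here $W_v|_y=\gr_{\nu_y}W_v$. All $W_v$ have the same rank, since $E$ is connected. Let $\kS\subset\kT$ consist of the collections with all $W_v$ semistable of slope $0$. Lemma~\ref{basis} gives a functor $\gr$ from parabolic bundles to $\kT$.

Let $N_0$ be a common multiple of $n$ and all $e_v$; below $N$ is always a multiple of $N_0$. An object is \emph{of level $N$} if all its degrees and norms lie in $\frac1N\ZZ$.

\begin{lemma}\label{level}
\begin{enumerate}
\item $\kS$ is an abelian category with objects of finite length, and each functor $W\mapsto W_v$ is faithful on it.
\item For each $r$ there is $N$ such that all objects of $\kS$ of rank at most $r$ are of level $N$.
\end{enumerate}
\end{lemma}
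\begin{proof}
(1) For a morphism of semistable objects of slope $0$ in $\kT_v$, the coimage has degree $\ge0$ and the image has degree $\le0$. So their norms coincide. Hence the kernel and the cokernel are semistable of slope $0$ and commute with taking fibres, so they glue. The image has the same rank on all components, which gives faithfulness.

(2) Decompose each $W_v$ according to the classes of degrees modulo $\frac1{N_0}\ZZ$. Let $W_i$ be all the resulting summands, lying over $v(i)$, of ranks $r_i$, with degrees in $\al_i+\frac1{N_0}\ZZ$. The equality $\deg W_i=0$ gives
\[
 r_iE_{v(i)}^2\al_i+\sum\nolimits_{j\ne i}r_{ij}\al_j\in\tfrac1{N_0}\ZZ .
\]
Here $r_{ij}\ge0$ is the total rank of the common parts of the fibres of $W_i$ and $W_j$ at the nodes, and $r_{ij}=0$ if $v(i)=v(j)$. For $u\ne v(i)$ we have $\sum_{v(j)=u}r_{ij}=r_iE_u\cdot E_{v(i)}$. Choose $Z=\sum z_vE_v$ with all $z_v>0$ and all $Z\cdot E_v<0$. After its $j$-th column is multiplied by $z_{v(j)}$, the matrix of this system is strictly diagonally dominant. So it is invertible. It is integral, and only finitely many matrices occur in bounded rank.
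\end{proof}

\section{Kahn's reduction}

From now on $Y$ is a log resolution. Fix $N$, and let $P$ be the direct sum of the twists $\bA(Z')$ of level $N$, where $Z'$ is supported on $\Sigma$ and has coefficients in $[0,1)$. For a rational cycle $Z=\sum_{v\in I}z_vE_v\ge0$ put
\[
 \tA=\sHom(P,P)_0^{\mathrm{op}},\qquad\kI_Z=\sHom(P,P)_{>Z},\qquad\La_Z=\tA/\kI_Z .
\]
Then $\La_Z$ is a projective non-commutative curve with support $E$. Note that the cycle $Z=0$ gives the reduced curve.

\begin{prop}\label{orders}
\begin{enumerate}
\item The functor $F\mapsto\sHom(P,F)_0$ identifies the parabolic bundles of level $N$ with the category $\VB(\tA)$ of locally projective $\tA$-modules. If $\kH=\sHom(F,G)$, the sheaf of homomorphisms between the reductions modulo $\kI_Z$ is $\kH_0/\kH_{>Z}$.
\item $\VB(\La_0)$ is the category of objects of $\kT$ of level $N$, and reduction modulo $\kI_0$ is the functor $\gr$.
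\item Every vector bundle over $\La_Z$ lifts to $\tA$.
\end{enumerate}
\end{prop}
\begin{proof}
Complete at $y\in E_v$, $v\in I$. By Lemmas~\ref{split} and~\ref{zeta}, every object of $\kT_v$ becomes an orthogonal sum of shifts of $\bar D_ve$, for an idempotent $e$ of degree and norm $0$. For the object $\gr_vF$, lift $e$ to an idempotent $\tilde e$ of the completed stalk of $\bA_0$, and lift the generators to $\tilde eF$. We get a morphism from a sum of twists of $\bA\tilde e$ to $F$ which is an isomorphism on $\gr_v$. It is an isomorphism by Nakayama's lemma, as in Lemma~\ref{basis}. So $F$ is locally a direct summand of a multiple of $P$. This gives (1), with inverse functor $P\otimes_{\tA}-$.

Let $\kI_v\subset\tA$ be given by $w_v>0$. For the same reason, $\VB(\tA/\kI_v)$ is the level $N$ part of $\kT_v$. We have $\kI_0=\bigcap\kI_v$. At a node of $E$, Lemma~\ref{basis} gives $\tA/(\kI_u+\kI_v)=\End(P|_y)^{\mathrm{op}}$. So (2) is Milnor's description of projective modules over a fibre product of rings \cite[\S2]{mil}.

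For (3), cover $E$ by two affine open sets. Projective modules and their isomorphisms lift modulo nilpotent ideals. So the bundle lifts compatibly to all $\tA/\kI_Z^j$, and Grothendieck's existence theorem \cite[5.1.4]{ega} applies.
\end{proof}

\begin{defin}
Let $\CM_N(A)$ consist of the modules $M$ whose semistable model $F$ is of level $N$. The \emph{reduction functor} $R_Z:\CM_N(A)\to\VB(\La_Z)$ is
\[
 R_Z(M)=\La_Z\otimes_{\tA}\sHom(P,F)_0 .
\]
A vector bundle over $\La_Z$ is \emph{semistable} if its restriction to $\La_0$ lies in $\kS$.
\end{defin}

We next describe $\kT_v$ in terms of the curve $C_v$. At each node $y$ fix a simple graded $\bA|_y$-module with rational degrees. A fibre $W_v|_y$ is a sum of its shifts. We call these shifts $(\al,\be)\in\RR^2/\rho_y\ZZ^2$ the \emph{weights} of $W_v$ at $y$; the first coordinate refers to $v$.

Fix a simple graded submodule $S_v\subset\bar D_v$ with the induced norms, and let $S_v^\al$ be $S_v$ with degrees raised by $\al$. Sorting degrees modulo $\frac1{n_v}\ZZ$ decomposes $\kT_v$ into subcategories $\kT_v^\al$, $\al\in\RR/\frac1{n_v}\ZZ$, where the underlying modules in $\kT_v^\al$ are multiples of $S_v^\al$. The module $S_v$ has endomorphism field $\ell_v$ in degree $0$. So its completion at $y$ is a sum of non-isomorphic simple modules, one for each $x\in C_v$ over $y$. At a node they have rational weights $(p_x,q_x)$, and the $p_x$ run once through a coset of $\frac1{n_v}\ZZ$ modulo $\rho_y\ZZ$.

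For $W\in\kT_v^\al$, let $H$ be the $\ell_v$-space of module maps $S_v^\al\to W$ of degree $0$. At a point $x$ over a free point, the maps of non-negative norm form an $\kO_x$-lattice in $H$. At a point over a node, the operator norm divided by $\rho_y$ is a norm for $\ord_x$. So $H$ is a parabolic bundle on $C_v$ in the usual sense. By the local decomposition used in Proposition~\ref{orders}, $W\mapsto H$ is an equivalence, with the appropriate restriction on weights at non-exceptional curves. A weight $\theta\in\RR/\ZZ$ of $H$ at $x$ gives the weight
\begin{equation}\label{weight}
 (p_x+\al,\;q_x+\rho_y\theta)
\end{equation}
of $W$. Adding $\theta$ to the norm of one vector of an orthogonal basis of $H$ at $x$ adds $\theta\rk S_v/n_v$ to $\deg W$. Hence $\mu(W)=\mu(S_v)+\al E_v^2+\mu(H)/n_v$.

We now remove some components of $E$. For a connected subset $J\subset I$, call a node \emph{inner} if both its branches are in $J$, and \emph{outer} if exactly one is. Suppose that each outer node carries rational numbers $c_y\ge0$, $\eps_y>0$ and $b_y$. Put $m_x=m_y=\rho_y/\eps_y$ for $x$ over an outer node, and $m_x=\infty$ for $x$ over an inner one. For $v\in J$ set
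\[
 s_v=E_v^2+\sum_{y\in E_v\text{ outer}}c_y,\qquad n_v\ka_v=2g_v-2+\sum_{x\in C_v\text{ over nodes}}\Big(1-\frac1{m_x}\Big).
\]
Let $Q_J$ be the intersection matrix of $J$ with the diagonal replaced by the $s_v$. We call these data a \emph{stage} if the following conditions hold.
\begin{enumerate}
\item[(S1)] The numbers $m_y$ and $c_ym_y$ are integers.
\item[(S2)] Restriction identifies $\kS$ with the category of collections $(W_v)_{v\in J}$, semistable of slope $0$ and glued at the inner nodes, whose weights at the outer nodes satisfy $\be-c_y\al\in b_y+\eps_y\ZZ$.
\item[(S3)] $Q_J$ is negative definite and maps $(a_v)_{v\in J}$ to $(\ka_v)_{v\in J}$.
\end{enumerate}
The first stage is $J=I$, with $c_y=0$ and $\eps_y=1/e_u$ at the node on a non-exceptional curve $E_u$. Indeed, then $\ka_v=L\cdot E_v$ by Lemma~\ref{adj}.

At any stage we subtract $(c_y(p_x+\al)+b_y-q_x)/\rho_y$ from the norm of $H$ at each outer point $x$. Then the condition in (S2) says that the weights of $H$ at $x$ lie in $\frac1{m_x}\ZZ$. Moreover,
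\begin{equation}\label{star}
 \mu(W)=\gamma_v+s_v\al+\mu(H)/n_v,
\end{equation}
where $\gamma_v$ is rational and does not depend on $\al\in\RR$.

\begin{lemma}\label{prune}
Suppose that $|J|>1$ and $\ka_u<0$ for some $u\in J$. Then $E_u$ has a single inner node $y$, say $y\in E_v$. The set $J\setminus\{u\}$ is a stage with $c_y=-1/s_u$, $\eps_y=\ka_u/s_u$, a suitable $b_y$, and the old data at its other outer nodes. Moreover, $a_u=c_ya_v+\eps_y$.
\end{lemma}
\begin{proof}
As $\ka_u<0$, the curve $C_u$ is $\mathbb P^1$, it has exactly one inner point $x$, and it has at most one outer point with $m_{x'}>1$. Call this multiplicity $m$, with $m=1$ if there is no such point. Then $\rho_y=1/n_u$ and $\ka_u=-\rho_y/m$.

On $\mathbb P^1$ with two marked points every parabolic bundle is a sum of line bundles. So the semistable bundles of a given slope form a semisimple category. A line bundle of given degree is determined by its weight $\theta$ at $x$, and the possible degrees are $\theta+\frac1m\ZZ$. By \eqref{weight} and \eqref{star}, $W_u\mapsto W_u|_y$ is therefore an equivalence from the objects allowed in (S2) to the graded modules whose weights satisfy
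\[
 s_u\al+\be\in\mathrm{const}+\ka_u\ZZ .
\]
Exchanging the coordinates gives (S2). This set of weights is invariant under $\rho_y\ZZ^2$, which gives (S1). Finally, $s_v$ increases by $c_y$ and $\ka_v$ decreases by $\eps_y$. So (S3) follows by eliminating $a_u$ with the equation $s_ua_u+a_v=\ka_u$.
\end{proof}

Apply the lemma as long as possible. At the last stage one of the following holds; the statements about $a_v$, $v\in I$, follow from (S3) and Lemma~\ref{prune}.
\begin{enumerate}
\item[(i)] $J=\{v\}$ and $\ka_v<0$. Then $\min a_v>0$.
\item[(ii)] All $\ka_v=0$. Then $\min a_v=0$.
\item[(iii)] All $\ka_v\ge0$ and some $\ka_v>0$. Then $a_v\le0$ on $J$, and $\min a_v<0$.
\end{enumerate}
Define the \emph{canonical cycle} $Z_0=\sum z^0_vE_v$ as follows. On the last $J$ put $z_v^0=\max(0,-a_v)$, and for each removed component put $z^0_u=c_yz^0_v$. Then $\ga=-Z_0+(\ga+Z_0)$ is the Zariski decomposition of $\ga$, with nef part $-Z_0$. We have $Z_0=0$ if and only if all $a_v\ge0$.

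For a semistable $F$ put $\tau F=F(L-\ga)$. This is an autoequivalence of the category of semistable parabolic bundles.

\begin{prop}\label{coh}
For semistable $F,G$ put $\kH=\sHom(F,G)$.
\begin{enumerate}
\item $\rH^1(Y,\kH_0)$ is naturally dual to
\[
 \Hom(G,\tau F)/\{\psi\mid w_v(\psi)>-a_v\text{ for all }v\in I\}.
\]
\item Let $Z\ge0$. The surjection $\rH^1(\kH_0)\to\rH^1(\kH_0/\kH_{>Z})$ is bijective for all $F,G$ if and only if $Z+\ga\ge0$.
\item $\rH^1(Y,\kH_{>Z_0})=0$.
\end{enumerate}
\end{prop}
\begin{proof}
For a locally free sheaf $\kE$ on $Y$, the space $\rH^1(Y,\kE)$ is dual to $\rH^1_E(Y,\kE^\vee\otimes\omega_Y)$ \cite[p.~188]{lip}. Also, $\rH^1_E(Y,\kE)$ is the space of principal parts $\rH^0(Y,\kE(*E)/\kE)$. Put $\kK=\sHom(G,\tau F)$. Lemma~\ref{split}(3), applied to the endomorphisms of $F\oplus G$, shows that the reduced trace identifies
\[
 \kH_0^\vee\otimes\omega_Y=\kK_{>-\ga},\qquad\kH_{>Z}^\vee\otimes\omega_Y=\kK_{-\ga-Z}.
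\]

(1) Let a principal part for $\kH_0$ have polar divisor $Z'\ge0$. Along each component $E_v$ of $Z'$ it has a well defined non-zero leading term $\gr_vF\to\gr_vG$, and \eqref{slope} gives $Z'\cdot E_v\ge0$. Hence $Z'=0$, and $\rH^1_E(\kH_0)=0$. By duality $\rH^1(\kK_{>-\ga})=0$. So
\[
 \rH^1_E(\kK_{>-\ga})=\rH^0(Y\setminus E,\kK_0)/\rH^0(Y,\kK_{>-\ga}),
\]
and Theorem~\ref{model} gives (1).

(2) The map $\rH^1(\kH_{>Z})\to\rH^1(\kH_0)$ is dual to $\rH^1_E(\kK_{>-\ga})\to\rH^1_E(\kK_{-\ga-Z})$. By (1), it is zero exactly when every $\psi\in\Hom(G,\tau F)$ satisfies $w_v(\psi)\ge-a_v-z_v$ for all $v\in I$. We always have $w_v(\psi)\ge0$, with equality for the identity of $G=\tau F$.

(3) Put $a'_v=a_v+z^0_v$. Then $a'_u=c_ya'_v+\eps_y$ whenever $u$ is removed, and $Q_Ja'\le0$ at the last stage. Let $\psi$ be a principal part for $\kK_{-\ga-Z_0}$. Let $d_v=\max(0,-w_v(\psi)-a'_v)$ be its pole orders, and put $d'_v=d_v+a'_v$. If $d_v>0$, the leading term $\psi_v:\gr_vG\to\gr_v\tau F$ is non-zero of degree $-d'_v$. It has $\nu_y(\psi_v)\ge-d'_u$ at a node on another component $E_u$ of $E$, and $\nu_y(\psi_v)\ge0$ elsewhere.

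We claim that at every stage $\nu_y(\psi_v)\ge-c_yd'_v$ whenever $v\in J$, $d_v>0$ and $y\in E_v$ is outer. By \eqref{slope} the claim implies
\begin{equation}\label{pole}
 (Q_Jd')_v\ge0\quad\text{if }v\in J,\ d_v>0 .
\end{equation}
The claim holds at the first stage. Let $u$ be removed as in Lemma~\ref{prune}. If $d_u>0$, then \eqref{pole} for $u$ gives $d_u\le c_yd_v-\eps_y$. So $d_v=0$ implies $d_u=0$, and $d_v>0$ implies $d_u<c_yd_v$. In the latter case
\[
 \nu_y(\psi_v)\ge-d'_u>-c_yd'_v-\eps_y .
\]
But $\psi_v$ induces a non-zero map of fibres of bidegree $(-d'_v,\nu_y(\psi_v))$. This bidegree is thus a difference of two weights, and (S2) gives $\nu_y(\psi_v)+c_yd'_v\in\eps_y\ZZ$. The claim follows.

At the last stage, \eqref{pole} and $Q_Ja'\le0$ give $d\cdot Q_Jd\ge0$. So $d_v=0$ on $J$. Going back through the stages, all $d_v=0$, that is, $\psi=0$.
\end{proof}

\begin{theorem}[Cf. {\cite[Theorem 2.13]{dg}, \cite[Theorem 1.4]{kahn}}]\label{main}
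Let $Y$ be a log resolution and $Z=\sum z_vE_v\ge0$ a rational cycle on $E$.
\begin{enumerate}
\item For each $r$ there is $N$ such that $\CM_N(A)$ contains all \cm\ modules of rank at most $r$. A vector bundle over $\La_Z$ is isomorphic to some $R_Z(M)$ if and only if it is semistable.
\item The functors $R_Z$, for all $N$, are injective on isomorphism classes if and only if
\[
 z_v+a_v\ge0\quad\text{for all }v\in I .
\]
\item The functor $R_{Z_0}$ is full and reflects isomorphisms. In particular, $M$ is indecomposable if and only if $R_{Z_0}(M)$ is. If $A$ is log canonical, then $Z_0=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Theorem~\ref{model}, Lemma~\ref{level} and Proposition~\ref{orders}. In (3), fullness follows from Propositions~\ref{orders}(1) and~\ref{coh}(3). Isomorphisms are reflected by Nakayama's lemma. So $\End M\to\End R_{Z_0}(M)$ is surjective with kernel in the radical.

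Suppose that $Z+\ga\ge0$ and $R_Z(M)\simeq R_Z(M')$. Choose $Z'$ with $Z'\ge Z$ and $Z'\ge Z_0$, and cover $E$ by affine open sets $U_1,U_2$. On each of them the isomorphism lifts to $\La_{Z'}$. So $R_{Z'}(M')$ is obtained from $R_{Z'}(M)$ by regluing on $U_1\cap U_2$ with an automorphism $1+h$, where $h$ vanishes modulo $\kI_Z$ and is therefore nilpotent. Regluing with $1+sh$ gives a flat family $W_s$ over the affine line. All its members restrict to $R_Z(M)$, so by (1) they come from semistable parabolic bundles.

By Proposition~\ref{coh}(2), applied to $Z$ and to $Z'$, the space $\rH^1(\sHom(W_t,W_s))$ is isomorphic to $\rH^1(\sHom(R_ZM,R_ZM))$ for all $s,t$. The Euler characteristic is constant, so $\dim\Hom(W_t,W_s)$ does not depend on $s$. By Grauert's theorem the identity of $W_t$ extends to a family of maps $W_t\to W_s$. These are isomorphisms for $s$ near $t$. The line is irreducible, so $W_0\simeq W_1$. Hence $R_{Z_0}(M)\simeq R_{Z_0}(M')$, and $M\simeq M'$ by (3).

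Conversely, suppose that $z_v+a_v<0$ for some $v$. By Proposition~\ref{coh}(2) there are semistable $F,G$, of some level $N$, and a non-split extension $0\to G\to F'\to F\to0$ in $\VB(\tA)$ which splits modulo $\kI_Z$. Then $F'$ is semistable and has the same reduction as $F\oplus G$. As the extension does not split, the long exact sequence gives
\[
 \dim\rH^1(\sHom(F,F')_0)<\dim\rH^1(\sHom(F,F\oplus G)_0).
\]
So $F'\not\simeq F\oplus G$, and by Theorem~\ref{model} the underlying modules are not isomorphic.
\end{proof}

\section{\cm\ type}

We need one fact about a smooth projective curve $C$ of genus $g$ with finitely many marked points $x$ of finite multiplicities $m_x$. Put $\ka=2g-2+\sum(1-1/m_x)$. We consider parabolic bundles whose weights at $x$ lie in $\frac1{m_x}\ZZ/\ZZ$. Such a bundle is \emph{balanced} if at each $x$ all these weights occur equally often.

\begin{lemma}\label{bal}
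\begin{enumerate}
\item Let $\ka>0$, let $r$ be a positive integer divisible by all $2m_x$, and let $r\mu\in\ZZ$. Then there are infinitely many stable balanced bundles of rank $r$ and slope $\mu$. For two non-isomorphic ones, $\dim\Ext^1=r^2\ka/2$.
\item Let $C=\mathbb P^1$. Suppose that the multiplicities are $(m,m)$ and $m\mu\in\ZZ$, or that they are $(2,2,m)$ and $2m\mu\in\ZZ$. Then there is a semistable balanced bundle of rank $2m$ and slope $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $H,H'$ have ranks $r,r'$ and slopes $\mu,\mu'$. The sheaf of maps $H'\to H$ has degree $rr'(\mu-\mu')$ minus the sum of the fractional parts of all differences of weights. If $H$ is balanced, Riemann--Roch therefore gives
\[
 \chi(H',H)=rr'(\mu-\mu'-\ka/2),\qquad\chi(H',H')\ge-r'^2\ka/2 .
\]
The stack of balanced bundles of rank $r$ and slope $\mu$ is non-empty and smooth of dimension $-\chi(H,H)=r^2\ka/2$. The stack of pairs $H'\subset H$, with $H'$ a subbundle of a given numerical type, has dimension $-\chi(H,H)+\chi(H',H/H')$. If $0<r'<r$ and $\mu'\ge\mu$, then $\chi(H',H/H')\le-r'(r-r')\ka/2<0$. On a quasi-compact open substack only finitely many such types occur. So the stable bundles are dense, and (1) follows.

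(2) In the first case take two copies of each line bundle of degree $\mu$ with weights $(\theta,\mu-\theta)$, $\theta\in\frac1m\ZZ/\ZZ$.

In the second case let $0\le\eta\le\frac12$. Take $\kO^2$ and three distinct lines in $\fK^2$, one for each marked point. At these points give the chosen line and its complement the norms $(\frac12,0)$, $(0,-\frac12)$ and $(\mu+\eta,\mu-\eta)$. The slope is $\mu$. A constant line subbundle passes through at most one chosen line, so it has degree at most $\mu$. Any other has degree at most $-1+\frac12+\mu+\eta\le\mu$. So the bundle is semistable. For each $\theta\in\frac1m\ZZ/\ZZ$ choose $\eta$ such that the third pair of weights is $\{\theta,2\mu-\theta\}$, and take the direct sum.
\end{proof}

\begin{theorem}[Cf. {\cite[Corollary 3.4]{dg}}]\label{type}
Let $Y$ be a log resolution and $a=\min_{v\in I}a_v$. Then $A$ is \cm\ finite if $a>0$, tame if $a=0$, and wild if $a<0$. Consequently, $A$ is \cm\ finite if it is log terminal, tame if it is log canonical but not log terminal, and wild otherwise.
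\end{theorem}
\begin{proof}
The second assertion follows from the first, since by Theorem~\ref{res} every log discrepancy occurs on some log resolution. We use the last stage $J$. If $a\ge0$, Theorem~\ref{main} identifies the indecomposables of $\CM(A)$ with those of $\kS$.

\smallskip
\emph{The case $a>0$.} Here $J=\{v\}$, and $C_v$ is a weighted projective line with $\ka<0$. Such a line has only finitely many indecomposable bundles up to twist by the canonical sheaf \cite[\S5.4]{gl}. So it has only finitely many with slope in a bounded interval. By \eqref{star}, an indecomposable object of $\kS$ is given by $\al\in[0,1/n_v)$ and an indecomposable bundle $H$ of slope $-n_v(\gamma_v+s_v\al)$. Since $s_v\ne0$, the bundle $H$ determines $\al$. So there are finitely many such objects.

\smallskip
\emph{The case $a=0$.} By Lemma~\ref{level}(1), the subspace factored out in Proposition~\ref{coh}(1) is the kernel of $\gr$. The functor $\gr$ is full and dense, so $\tau$ descends to an autoequivalence of $\kS$. By Proposition~\ref{coh}, $\Ext^1_\kS(W,W')$ is naturally dual to $\Hom_\kS(W',\tau W)$. So exactly one arrow starts and one ends at each vertex of the Ext-quiver of $\kS$. By Gabriel's criterion \cite[\S1.7]{ck}, this implies that all indecomposables are uniserial.

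For $W$ uniserial and $T$ simple, $\Ext^1(W,T)$ is $\fK$ if $T\simeq\tau\soc W$, and $0$ otherwise. The non-split extension stays non-split on $\soc W$, so it is uniserial. Hence there is exactly one indecomposable with a given top and length. In particular $A$ is not \cm\ finite, and an indecomposable is determined by its top and its rank.

Fix $r$. The objects of $\kS$ of rank at most $r$ are bundles over a single $\La_0$. They are glued from semistable parabolic bundles on the curves $C_v$, of finitely many numerical types. So they form a bounded set. As semistability is open, they are the members of a family $(W_t)$ over a scheme $B$ of finite type.

Bundles with endomorphism ring $\fK$ have a moduli algebraic space, locally of finite type, with tangent spaces $\Ext^1(W,W)$; it is the rigidification of an open substack of the stack of $\La_0$-bundles. The open subset of $B$ where $\End W_t=\fK$ and $\dim\Ext^1(W_t,W_t)\le1$ contains all simple objects of rank at most $r$. It maps to a part of this space of dimension at most $1$. So all these simple objects occur over a finite union $B_0\subset B$ of curves and points.

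The pairs $(t,t')\in B_0\times B$ such that $W_{t'}$ is indecomposable of rank $r$ and $\Hom(W_{t'},W_t)\ne0$ form a constructible set. Choose finitely many curves and points in it with the same image in $B_0$. Since the top determines an indecomposable of rank $r$, they carry all such indecomposables. We may take the curves smooth and affine.

Let $\Spec\Gamma$ be one of these curves. The proof of Proposition~\ref{orders}(3) lifts its family to a vector bundle $\kF$ over the pull-back of $\tA$ to $Y\times_X\Spec(R\hat\otimes\Gamma)$. Put $\kE=P_{-Z_1}\otimes_{\tA}\kF$. The module $\rH^1(\kE)$ is killed by a power of $\mathfrak m$, so it is finite over $\Gamma$. After removing finitely many points of the curve, it is flat. Then $\rH^0(\kE)$ is flat over $\Gamma$ and commutes with taking fibres. By Theorem~\ref{model} it is a family of the required \cm\ modules. So $A$ is tame.

\smallskip
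\emph{The case $a<0$.} Choose $o\in J$ with $\ka_o>0$. Take $N$ such that all $\gamma_v,p_x,q_x$ lie in $\frac1N\ZZ$, and replace the multiplicity $\infty$ at each inner point by $\rho_yN$. For large $N$, each curve $C_v$ with $\ka_v>0$ still has $\ka>0$. For $v\in J$ and $\al\in[0,1/n_v)\cap\frac1N\ZZ$ we want a semistable balanced bundle $H_{v,\al}$ on $C_v$ of slope $\mu=-n_v(\gamma_v+s_v\al)$, all of the same rank $r$.

If $\ka_v>0$, Lemma~\ref{bal}(1) gives stable ones. If $\ka_v=0$, then $v\ne o$, so $C_v$ has an inner point. Hence $C_v=\mathbb P^1$, and there are two possibilities.
\begin{itemize}
\item There are two inner points, and all outer multiplicities are $1$. The inner points have the same multiplicity $m$, equal to $N/n_v$ or $2N/n_v$. By (S1), $s_v\in\ZZ$, so $m\mu\in\ZZ$.
\item The multiplicities are $(2,2,m)$, where $m=N/n_v$ belongs to the only inner point. By (S1), $2s_v\in\ZZ$, so $2m\mu\in\ZZ$.
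\end{itemize}
So Lemma~\ref{bal}(2) applies, and all $H_{v,\al}$ exist for sufficiently divisible $r$.

Let $W_v$ correspond to $\bigoplus_\al H_{v,\al}$. By \eqref{weight}, its fibre at an inner node $y$ contains each weight of $\frac1N\ZZ^2/\rho_y\ZZ^2$ exactly $r/(\rho_yN)$ times. So the $W_v$ can be glued, and (S2) gives an object $W\in\kS$. Construct $W'$ in the same way, with $H'_{o,\al}\not\simeq H_{o,\al}$ for all $\al$.

By Lemma~\ref{level}(1), $\End(W\oplus W')$ embeds in a product of copies of $\fK$, so it is such a product. Let $S$ and $T$ be the indecomposable summands containing $H_{o,0}$ and $H'_{o,0}$. They are \emph{orthogonal bricks}: their endomorphism rings are $\fK$, and there are no non-zero maps between them. Since $\rH^1$ is right exact, $\Ext^1_\kS(S,T)$ maps onto $\Ext^1(H_{o,0},H'_{o,0})$. So it has dimension at least $3$ for large $r$.

We use the following construction twice (cf. \cite{rin}). Given orthogonal bricks $S,T$ and independent classes $\xi_0,\xi_1,\xi_2\in\Ext^1(S,T)$, send a finite dimensional $\fK\langle x,y\rangle$-module $U$ to the extension of $S\otimes U$ by $T\otimes U$ with class $\xi_0\otimes1+\xi_1\otimes x+\xi_2\otimes y$. A morphism of two such extensions is a pair of linear maps compatible with the classes. So this exact functor is fully faithful.

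Lift $S,T$ to semistable $F,G$, and lift the $\xi_i$ to cocycles with values in $\sHom(F,G)_0$. We get an exact functor $U\mapsto F^U$ to semistable parabolic bundles whose composition with $\gr$ is fully faithful. Hence $M(U)=\rH^0(Y,F^U_{-Z_1})$ preserves indecomposability and reflects isomorphism classes. It remains to obtain a bimodule.

Put $h(U)=\dim\rH^1(F^U_{-Z_1})$. This is a fixed multiple of $\dim U$ minus the rank of the connecting map $\partial_0\otimes1+\partial_1\otimes x+\partial_2\otimes y$, where the $\partial_i$ have finite rank. By Amitsur's theorem, two generic $d\times d$ matrices lie in a division subring of the matrix algebra. Row reduction over this division ring shows that the generic rank is divisible by $d$, an observation from \cite{iqs}. So the generic value of $h(U)/\dim U$ in each dimension is a non-negative integer. Therefore $h(U)/\dim U$ attains its minimum, and does so on a dense open set of modules of some dimension $d\ge2$.

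Since $h$ is subadditive, the modules attaining the minimum are closed under extensions. On them $h$ is additive, so $M$ is exact. Choose among them non-isomorphic simple modules $U_1,U_2$ of dimension $d$. Then $\dim\Ext^1(U_1,U_2)=d^2\ge3$. The construction above, for three independent classes $\eta_i$, gives a fully faithful functor $\Psi$. By exactness, $M(\Psi U)$ is the extension of $M(U_1)\otimes U$ by $M(U_2)\otimes U$ with class
\[
 M(\eta_0)\otimes1+M(\eta_1)\otimes x+M(\eta_2)\otimes y .
\]
The same formula with $U=\fK\langle x,y\rangle$ defines a finitely generated bimodule, free over $\fK\langle x,y\rangle$. Tensoring with it gives the modules $M(\Psi U)$. So $A$ is wild.
\end{proof}

\section{Examples}

Here $R=\fK[[u,v]]$, $A$ is any maximal order in $D$, and $Y$ is the blow-up of the closed point. So $E$ is irreducible, $E^2=-1$ and $a=-L\cdot E$.

\begin{exam}\label{ex1}
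Let $q\in\fK$ be a primitive $e$-th root of unity, and let $D$ be generated by $x,y$ with
\[
 x^e=v,\qquad y^e=u(u-v),\qquad xy=qyx .
\]
The tame symbol gives the ramification index $e$ on the lines $u=0$ and $u=v$, and the index $e'=e/\gcd(e,2)$ on $v=0$. By Theorem~\ref{res}, $Y$ is a log resolution, and $a=2/e+1/e'-1$. So $A$ is \cm\ finite for $e\le2$, tame for $e=3,4$, and wild for $e\ge5$.

For $e=3$ this is \cite[Example 4.2]{dg}. The cover $C$ of $E$ is elliptic, and all $m_x=1$. By \eqref{star}, the indecomposable modules of rank $r$ over $A$ correspond to the indecomposable bundles of rank $r$ on $C$ with slope in a fixed half-open interval of length $1$. They form $r$ families parametrized by $C$. The list in \cite{dg} has $r-1$ further families, coming from bundles of degree $0<d<r$. Such a bundle has only $d$ independent sections, so it is not generically globally generated, and these families should be omitted.
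\end{exam}

\begin{exam}\label{ex2}
Let $\fK$ have characteristic $p$, let $j>0$ be prime to $p$, and let $D$ be given by
\[
 x^p-x=(v/u)^j,\qquad y^p=u,\qquad yx=(x+1)y .
\]
It is unramified outside the line $u=0$. Along this line $x$ and $y$ have the values $-j/p$ and $1/p$. Their leading terms commute and generate a purely inseparable extension of $\gr K$ of degree $p^2$. So the ramification index is $p$, and the monomials $x^iy^l$ with $0\le i,l<p$ are orthogonal. Among them only $x^{p-1}$ has non-zero reduced trace, namely $-1$. Hence $\de=(p-1)j/p$.

Along $E$ we have $\de=0$, and the cover is the curve $x^p-x=\xi^j$, where $\xi=v/u$. Its genus is $g=(p-1)(j-1)/2$. Thus
\[
 L\cdot E=-2+(p-1)(j+1)/p=(2g-2)/p .
\]
As $L^+\cdot E=L\cdot E+1/p$ and $\rho=1/p$ at the node, Lemma~\ref{adj} shows that $Y$ is a log resolution. So the reduction $R_{zE}$, $z\ge0$, is one-to-one exactly when $z\ge(2g-2)/p$. The order $A$ is \cm\ finite for $j=1$, tame for $(p,j)=(2,3)$ and $(3,2)$, and wild in all other cases. For every $j$ its centre is regular, and it ramifies along a single smooth curve with index $p$.
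\end{exam}

\end{document}
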